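\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\GOE}{\mathrm{GOE}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}{Question}[section]
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Random matrix statistics on the sphere]{Random matrix statistics for the Anderson Hamiltonian on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

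\begin{document}

\begin{abstract}
We study the high energy spectrum of the Schr\"odinger operator on the round two-sphere whose potential is white noise. We prove that for almost every realization of the noise, the level spacings follow the law of the Gaussian orthogonal ensemble (GOE). The operator is fixed: neither the manifold nor the coupling constant varies with the energy. The proof tests the potential against products of spherical harmonics. This can be viewed as an FBI type transform, in place of the geodesic X-ray transform that governs smooth potentials, and its invertibility yields an exact GOE component in each spectral cluster.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

The energy levels of a quantum particle in a small disordered sample are expected to be spaced like the eigenvalues of a large random matrix. This was proposed by Gor'kov and Eliashberg \cite{GE} and derived by Efetov \cite{Ef} with non-rigorous supersymmetric methods. The conjecture of Bohigas, Giannoni and Schmit \cite{BGS} makes the same prediction when chaotic classical motion replaces the disorder. For real operators the predicted law is that of the GOE.

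The rigorous results concern sequences of operators. Valk\'o and Vir\'ag \cite{VV} obtained GOE statistics for lattice Schr\"odinger operators on suitable long boxes with vanishing disorder. There are related results for one-dimensional decaying potentials \cite{KVV}. Bulk universality holds for random band matrices of growing band width \cite{YY, DYYY}, and the smoothed number variance of random hyperbolic surfaces of growing genus has the GOE limit \cite{Ru}. We know of no single Schr\"odinger operator on a compact manifold whose level spacings have been proved to follow the GOE law.

In this article we prove this for the standard continuum model of disorder, the Anderson Hamiltonian, on the round sphere. One step of the proof is related to work of Dos Santos Ferreira, Kurylev, Lassas, Liimatainen and Salo on the linearized Calder\'on problem \cite{DKLLS}. They observed that two Gaussian beams on \emph{different} geodesics multiply to a wave packet, so that integration against such products is an FBI type transform. They used this to recover singularities. We use products of spherical harmonics, which give a similar transform, to show that a random potential can produce every symmetric matrix on an eigenspace.

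We turn to the precise formulation. Let $\cH_a$ be the space of real spherical harmonics of degree $a$ on the unit sphere $\Sp$. Write $P_a$ for the projection onto $\cH_a$ and $E_a=a(a+1)$ for the eigenvalue of $-\Delta$ on it. Let $\xi$ be real white noise, so that its coefficients in an orthonormal basis are independent standard Gaussians.

\begin{definition}
Fix $\kappa>0$. The \emph{Anderson Hamiltonian} $H=-\Delta+\kappa\xi$ is the limit as $\Lambda\to\infty$ of
\[
H_\Lambda=-\Delta+\kappa\xi_\Lambda+c_\Lambda,\qquad \xi_\Lambda=\sum_{a\le\Lambda}P_a\xi,\qquad c_\Lambda=\kappa^2\sum_{1\le a\le\Lambda}\frac{2a+1}{4\pi E_a}.
\]
\end{definition}

The construction is recalled in the Appendix. The operator $H$ is self-adjoint and has discrete spectrum $\lambda_1\le\lambda_2\le\cdots$.

\begin{question}\label{question_main}
For a typical realization of $\xi$, are the gaps $\lambda_{k+1}-\lambda_k$, divided by their local mean, distributed according to the GOE law?
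\end{question}

The local mean is not constant, since the spectrum is concentrated near the numbers $E_l$. The next definition gives the right normalization. We write $\rho(x)=\frac{1}{2\pi}\sqrt{(4-x^2)_+}$ for the semicircle density.

\begin{definition}
Let $l\ge1$, $N=2l+1$ and $h=\kappa\sqrt{N/4\pi}$.
\begin{enumerate}
\item[(a)] The \emph{$l$th cluster} consists of the numbers
\[
x_j=(\lambda_{l^2+j}-E_l)/h,\qquad 1\le j\le N.
\]
\item[(b)] Its \emph{normalized spacings} are $s_j=N\rho(\gamma_j)(x_{j+1}-x_j)$ for $1\le j<N$, where $\int_{-2}^{\gamma_j}\rho=j/N$.
\end{enumerate}
\end{definition}

Let $p_{\GOE}$ be the Gaudin--Mehta law. This probability measure on $[0,\infty)$ is the limit of the expected distribution of normalized bulk spacings of the GOE \cite{Me}. Our first theorem answers Question \ref{question_main}.

\begin{thm}\label{thm_main1}
Let $\kappa>0$. Almost surely, as $l\to\infty$,
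\[
\frac1N\sum_{j=1}^N\delta_{x_j}\to\rho(x)\,dx\qquad\text{and}\qquad\frac1{N-1}\sum_{j=1}^{N-1}\delta_{s_j}\to p_{\GOE}
\]
in the sense of weak convergence.
\end{thm}

\begin{remark}
The proof uses the high multiplicity of the eigenvalues of the round sphere. It does not cover general surfaces, and it does not prove the conjecture of \cite{BGS}, which concerns deterministic chaotic systems.
\end{remark}

We also find the law of the spectrum near a given energy. Recall that $\mathrm{Sine}_1$ is the bulk limit of the GOE, scaled to have unit density.

\begin{thm}\label{thm_main2}
Let $\kappa>0$ and $E\in(-2,2)$. As $l\to\infty$, the point process $\{N\rho(E)(x_j-E)\}_{j=1}^N$ converges in distribution to $\mathrm{Sine}_1$.
\end{thm}

Only $O(\sqrt k)$ of the first $k$ gaps of $H$ lie between clusters or in an incomplete cluster. Theorem \ref{thm_main1} therefore gives a statement about the whole spectrum of one operator.

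\begin{cor}
For almost every $\xi$, the distribution of the first $k$ normalized spacings of $H$ converges to $p_{\GOE}$ as $k\to\infty$.
\end{cor}

Here is an outline of the proof. To first order, the $l$th cluster of $-\Delta+V$ is the spectrum of $P_lVP_l$. The space $\cH_l$ is spanned by Gaussian beams $b_\gamma$ attached to the great circles $\gamma$, so this matrix is described by
\[
\mathcal FV(\gamma,\gamma')=\int_{\Sp}V\,b_\gamma\overline{b_{\gamma'}}\,dx.
\]
For smooth $V$ only nearly coinciding circles matter, and the cluster is governed by the geodesic X-ray transform of $V$ \cite{We, Gu}. White noise contains all frequencies, and its matrix involves
\begin{itemize}
\item pairs of beams on \emph{different circles}, whose products are wave packets at the crossing points, and
\item \emph{all crossing angles}, so that these packets reach every frequency up to $2l$.
\end{itemize}
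In two dimensions, both the pairs of geodesics and the points of phase space form four-dimensional families. Accordingly, $V\mapsto P_lVP_l$ maps onto the symmetric matrices and has a uniformly bounded right inverse. It follows that $P_l\xi P_l$ is the sum of a GOE matrix and an independent matrix. Local statistics of such sums are known from the theory of Dyson Brownian motion \cite{LY, LSY}. The use of a Gaussian component goes back to Johansson \cite{Jo} and to Erd\H os, Schlein and Yau \cite{ESY}.

First order perturbation theory is not accurate enough. Its error is about $1$, while the mean spacing is about $l^{-1/2}$. We therefore split off a small part of the noise and linearize around the remainder, which is treated exactly. The main point is that the FBI transform stays invertible when the beams are distorted by this remainder. The splitting is done twice, first to control the density of eigenvalues on short intervals and then to find the local statistics.

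We end with further references. The Anderson Hamiltonian in two dimensions was constructed in \cite{AC, La}, and on compact surfaces in \cite{Mo}, where the Weyl law is proved. See also \cite{BDM, MO}. These works do not reach the scale of the level spacing. The qualitative fact that products of spherical harmonics realize all symmetric matrices is classical, and it enters Colin de Verdi\`ere's work on Arnold's transversality hypothesis \cite{CdV}. The semicircular shape of a cluster is analogous to the self-consistent Born approximation for Landau levels \cite{AU}.

Section \ref{sec_beams} inverts the FBI transform and treats the first order matrix. Section \ref{sec_regularity} introduces the regularity condition under which the results on Dyson Brownian motion apply. Section \ref{sec_cluster} constructs a matrix whose spectrum is exactly the cluster. The theorems are proved in Section \ref{sec_statistics}.

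\section{Products of Gaussian beams}\label{sec_beams}

From now on $l$ is large and $P=P_l$. Constants may depend on $\kappa$ but not on $l$. We write $\norm{\cdot}$, $\norm{\cdot}_{\HS}$ and $\norm{\cdot}_p$ for the operator, Hilbert--Schmidt and $L^p$ norms. For an $N\times N$ matrix $A$ we put
\[
\av{A}=N^{-1}\operatorname{tr}A,\qquad m_A(z)=\av{(A-z)^{-1}},\qquad z=E+i\eta,\quad\eta>0.
\]
The Stieltjes transform of $\rho$ is $m_{\mathrm{sc}}$. An event has \emph{overwhelming probability} if, for each $D$, its probability is at least $1-N^{-D}$ for large $N$. A GOE matrix $X$ is a centered Gaussian real symmetric matrix with $\E(\operatorname{tr}XA)^2=\frac2N\norm{A}_{\HS}^2$ for all real symmetric $A$.

\subsection{The FBI transform}
Let $\gamma$ be the oriented great circle spanned by orthonormal vectors $e_1,e_2$. Let $b_\gamma$ be the function $((e_1+ie_2)\cdot x)^l$, normalized in $L^2$. It is an eigenfunction concentrated within distance $l^{-1/2}$ of $\gamma$. Two different circles meet at a pair of antipodal points, and there $b_\gamma\overline{b_{\gamma'}}$ oscillates with covector $l(\dot\gamma-\dot\gamma')$. On the projective plane they meet only once, which is the admissibility condition of \cite{DKLLS}.

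Let $d\gamma$ be the invariant probability measure on oriented great circles. Schur's lemma gives $\int b_\gamma\otimes\overline{b_\gamma}\,d\gamma=P/N$. Hence
\[
N^2\iint\abs{\mathcal Ff(\gamma,\gamma')}^2\,d\gamma\,d\gamma'=\norm{PfP}_{\HS}^2.
\]
The next result is thus the Plancherel formula for $\mathcal F$, with a description of its range. Set
\[
\mathcal E=\cH_0\oplus\cH_2\oplus\cdots\oplus\cH_{2l}.
\]

\begin{prop}\label{prop_fbi}
For $f\in L^2(\Sp)$ one has
\begin{equation}\label{plancherel}
\norm{P_afP_b}_{\HS}^2=\sum_L\mu(a,b,L)\norm{P_Lf}_2^2.
\end{equation}
Here $\mu(a,b,L)=0$ unless $s=(a+b+L)/2$ is an integer and $s\ge a,b,L$. In that case
\begin{equation}\label{mu_size}
\mu(a,b,L)\asymp\frac{(1+a)(1+b)}{[(1+s)(1+s-a)(1+s-b)(1+s-L)]^{1/2}}.
\end{equation}
In particular, for even $L\le2l$,
\begin{equation}\label{mu_lower}
\mu_L:=\mu(l,l,L)\asymp\frac{l^{3/2}}{(1+L)(1+2l-L)^{1/2}}\ge c>0,
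\end{equation}
and $Tf=PfP$ is an isomorphism from $\mathcal E$ onto the real symmetric operators on $\cH_l$.
\end{prop}

\begin{proof}
The kernel of $P_a$ is $\frac{2a+1}{4\pi}p_a(x\cdot y)$, where $p_a$ is the Legendre polynomial. Adams' formula \cite{Ad} states that
\[
p_ap_b=\sum_L\frac{2L+1}{2s+1}\,\frac{\alpha_{s-a}\alpha_{s-b}\alpha_{s-L}}{\alpha_s}\,p_L,\qquad\alpha_n=4^{-n}\binom{2n}{n}\asymp(1+n)^{-1/2},
\]
where $L$ runs over the values in the statement. Thus
\[
P_a(x,y)P_b(x,y)=\sum_L\mu(a,b,L)P_L(x,y)
\]
with coefficients satisfying \eqref{mu_size}. Integration against $f(x)\overline{f(y)}$ gives \eqref{plancherel}. By \eqref{mu_lower} the map $T$ is injective on $\mathcal E$. It is onto because $\dim\mathcal E=\sum_{r=0}^l(4r+1)=N(N+1)/2$.
\end{proof}

Since $\norm{fP_b}_{\HS}^2=\frac{2b+1}{4\pi}\norm{f}_2^2$, we also have
\begin{equation}\label{sum_rule}
\sum_a\mu(a,b,L)=\frac{2b+1}{4\pi}.
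\end{equation}

A potential mixes the beams of degree $l$ with those of other degrees. To measure this we use the weight
\[
B=(\abs{\Delta+E_l}+l)^{-1/2}.
\]

\begin{lemma}\label{lemma_hs}
If $f\in\mathcal E$, then $l\norm{BfB}_{\HS}\le Cl^{1/4}(\log l)\norm{PfP}_{\HS}$.
\end{lemma}

\begin{proof}
Let $w_a=l/(\abs{E_a-E_l}+l)$. By \eqref{plancherel} it suffices to show, for even $L\le2l$, that
\begin{equation}\label{weighted_sum}
\sum_{a,b}w_aw_b\,\mu(a,b,L)\le Cl^{1/2}(\log l)^2\mu_L.
\end{equation}
Call $a$ near if $\abs{a-l}\le l/4$, and far otherwise. We have $w_a\le(1+\abs{a-l})^{-1}$ for all $a$, and $w_a\le Cl(l+a)^{-2}$ for far $a$. Hence $\sum_aw_a\le C\log l$.

Suppose that $a$ and $b$ are near. If $L\le l$, then $s-L\ge l/4$ and $(1+s-a)(1+s-b)\ge1+L$. So $\mu(a,b,L)\le Cl(1+L)^{-1/2}$, while $\mu_L\asymp l/(1+L)$. If $L>l$, then $s-a$ and $s-b$ are at least $l/4$, so $\mu(a,b,L)\le Cl^{1/2}$. In both cases $\mu(a,b,L)\le Cl^{1/2}\mu_L$, and these terms satisfy \eqref{weighted_sum}.

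Suppose that $a$ is far. If $\mu(a,b,L)\ne0$, then $\abs{a-b}\le2l$, and so $w_a\le Cl(l+b)^{-2}$. By \eqref{sum_rule} these terms add up to at most
\[
C\sum_bw_b\frac{l(2b+1)}{(l+b)^2}\le C\log l.
\]
The terms with $b$ far are symmetric. Since $\mu_L\ge c$, this proves \eqref{weighted_sum}.
\end{proof}

\subsection{The first order matrix}
For the rest of the paper we take $\Lambda=l^{20}$ and $V=\kappa\xi_\Lambda$. With an independent white noise $\xi'$, define
\[
\Upsilon=\sum_{L\le2l,\ L\text{ even}}\Big(\frac{2}{N\mu_L}\Big)^{1/2}P_L\xi'.
\]
By Proposition \ref{prop_fbi}, $T\Upsilon=P\Upsilon P$ is exactly a GOE matrix. The coefficients of $h\Upsilon$ have variance $\kappa^2/(2\pi\mu_L)$, which is bounded by \eqref{mu_lower}.

For small $\tau\ge0$, let $V_\tau$ be the Gaussian field obtained from $V$ by lowering the variance of each coefficient in $\mathcal E$ from $\kappa^2$ to $\kappa^2(1-\tau/(2\pi\mu_L))$. Its law is rotation invariant, $V_0=V$, and
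\begin{equation}\label{splitting}
V_\tau=V_{\tau+t}+\sqrt t\,h\Upsilon\quad\text{in law},
\end{equation}
with independent terms on the right. We first find the density of eigenvalues of $M_\tau=PV_\tau P/h$ on a coarse scale.

\begin{prop}\label{prop_weak_law}
Let $\tau\to0$ as $l\to\infty$, let $I\subset(-2,2)$ be compact and let $\eps>0$. With overwhelming probability, $\abs{m_{M_\tau}(z)-m_{\mathrm{sc}}(z)}\le\eps$ for all $E\in I$ and $N^{-1/10}\le\eta\le10$.
\end{prop}

\begin{proof}
Let $G=(M_\tau-z)^{-1}$ and $m=\av G$. Let $k_x\in\cH_l$ be the unit vector $(4\pi/N)^{1/2}P(\cdot,x)$, and put
\[
g(x)=(Gk_x,k_x)=\frac{4\pi}{N}G(x,x).
\]
Then $m$ is the average of $g$ over $\Sp$. By rotation invariance, $\E g(x)=\E m=:\bar m$ for all $x$.

The derivative of $g(x)$ with respect to the potential, in the direction $f$, is $-h^{-1}\int f\,(Gk_x)^2$. Sogge's estimate \cite{So} gives $\norm u_4\le Cl^{1/8}\norm u_2$ for spherical harmonics $u$ of degree $l$. So $g(x)$ and $m$ are Lipschitz functions of the underlying standard Gaussians, with constant
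\[
CN^{-1/4}\eta^{-2}\le CN^{-1/20}.
\]
Their variances are therefore $O(N^{-1/10})$.

For a fixed operator $A$ on $\cH_l$, let $\mathcal S(A)=\E[M_\tau AM_\tau]$. The covariance of white noise is $\delta(x-y)$, and $\E[XAX]=\av A+A^T/N$ for the GOE. By \eqref{splitting},
\[
\mathcal S(A)=\frac{4\pi}{N}P\,A(x,x)\,P-\tau\big(\av A+A^T/N\big),
\]
where $A(x,x)$ acts by multiplication. Gaussian integration by parts yields
\[
1+z\bar m=\E\av{M_\tau G}=-\E\av{\mathcal S(G)G}=-\frac1{4\pi}\int_{\Sp}\E g(x)^2\,dx+\tau\E m^2+\frac\tau N\E\av{G^2}.
\]
Hence $1+z\bar m+(1-\tau)\bar m^2=O(N^{-1/10})$.

One root of this quadratic tends to $m_{\mathrm{sc}}(z)$, uniformly in $z$. The other has imaginary part at most $-c<0$. Since $\im\bar m>0$, it follows that $\bar m-m_{\mathrm{sc}}\to0$ uniformly. Gaussian concentration, and a union bound over a net of polynomially many $z$, finish the proof.
\end{proof}

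\section{The regularity condition}\label{sec_regularity}

Adding $\sqrt t\,X$ to a matrix produces GOE statistics if the spectrum of that matrix is evenly spread on a scale smaller than $t$. We use this condition in the following form.

\begin{definition}
A sequence of real symmetric matrices $A=A_N$ is \emph{semicircular above the scale $g$} if $\norm A\le N^C$ for some $C$ and, for every compact $I\subset(-2,2)$,
\[
\sup_{E\in I,\ g\le\eta\le10}\abs{\im m_A(z)-\im m_{\mathrm{sc}}(z)}\to0.
\]
For random matrices we require that, for each $I$ and $\eps>0$, the norm bound holds and the supremum is at most $\eps$ with overwhelming probability.
\end{definition}

We record three elementary facts.
\begin{enumerate}
\item[(R1)] The condition implies that the eigenvalue distribution converges weakly to $\rho$. Hence the convergence above also holds for $\eta\ge10$.
\item[(R2)] The condition is preserved by perturbations of operator norm $o(g)$. These multiply $\im m_A(z)$ by $1+o(1)$ when $\eta\ge g$.
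\item[(R3)] If a random $A$ satisfies the condition, a diagonal argument gives deterministic sets $\mathcal G_N$ such that $A\in\mathcal G_N$ with overwhelming probability, and every choice $A_N\in\mathcal G_N$ is a semicircular sequence. A limit that holds for all such sequences is uniform on $\mathcal G_N$. Thus we may condition on $A$.
\end{enumerate}

We now quote the results on Dyson Brownian motion. For deterministic $A$, let $m_t$ be the solution of
\begin{equation}\label{subordination}
m_t(z)=m_A(z+tm_t(z)),\qquad\im m_t>0.
\end{equation}
It is the Stieltjes transform of a probability density $\rho_t$, the free convolution of the spectrum of $A$ with the semicircle law of variance $t$, and $\abs{m_t}\le t^{-1/2}$ \cite{Bi}. Let $\gamma_{j,t}$ be the $j/N$ quantile of $\rho_t$. Let $y_1\le\dots\le y_N$ be the eigenvalues of $A+\sqrt t\,X$, where $X$ is a GOE matrix.

\begin{thm}[Landon--Yau \cite{LY}, Landon--Sosoe--Yau \cite{LSY}]\label{thm_dbm}
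Fix $\sigma>0$. Let $N^{\sigma-1}\le g$, $N^\sigma g\le t\le N^{-\sigma}r^2$ and $r\le N^{-\sigma}$. Suppose that $\norm A\le N^C$ and
\[
c\le\im m_A(E+i\eta)\le C\qquad\text{for }\abs{E-E_0}\le r,\quad g\le\eta\le10.
\]
Then the following hold for $\abs{E-E_0}\le r/2$.
\begin{enumerate}
\item[(a)] $\im m_t(z)\asymp1$ for $0<\eta\le10$. For each $\eps>0$, with overwhelming probability, $\abs{m_{A+\sqrt tX}(z)-m_t(z)}\le N^\eps/(N\eta)$ for all such $E$ and all $N^{\eps-1}\le\eta\le10$.
\item[(b)] Let $f\in C_c^\infty(\R)$, $\theta>0$ and $\abs{\gamma_{j,t}-E_0}\le r/2$. Then
\[
\E f\big(N\rho_t(\gamma_{j,t})(y_{j+1}-y_j)\big)
\]
differs by $o(1)$ from the corresponding expectation for the $i$th normalized spacing of the GOE, uniformly in $j$ and in $\theta N\le i\le(1-\theta)N$.
\item[(c)] The correlation functions of $\{N\rho_t(E)(y_j-E)\}$, tested against functions in $C_c^\infty$, converge to those of $\mathrm{Sine}_1$.
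\end{enumerate}
\end{thm}

Part (a) is the local law in \cite[Sections 3 and 7]{LY}, part (b) is the gap universality theorem in \cite[Section 2]{LY}, and part (c) is \cite[Theorem 2.2]{LSY}. They are stated there for diagonal $A$. This is no restriction, since the GOE is orthogonally invariant.

\begin{cor}\label{cor_dbm}
Let $\frac1{20}\le b<a<1$ and $\frac12N^{-b}\le t\le N^{-b}$. Let $A$ be deterministic and semicircular above the scale $N^{-a}$.
\begin{enumerate}
\item[(a)] $A+\sqrt t\,X$ is semicircular above the scale $N^{-9/10}$.
\item[(b)] For $f\in C_c^\infty(\R)$ and $\theta>0$, uniformly in $\theta N\le j\le(1-\theta)N$,
\[
\E f\big(N\rho(\gamma_j)(y_{j+1}-y_j)\big)\to\int f\,dp_{\GOE}.
\]
\item[(c)] If $e_N\to E\in(-2,2)$, then $\{N\rho(E)(y_j-e_N)\}$ converges in distribution to $\mathrm{Sine}_1$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{thm_dbm} applies with $g=N^{-a}$ and $r=N^{-1/50}$, at every $E_0$ in a compact set $I\subset(-2,2)$. For $E\in I$, the point $z+tm_t(z)$ is within $\sqrt t$ of $z$, and its imaginary part is at least $ct\ge g$. By \eqref{subordination} and (R1),
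\[
\im m_t(z)-\im m_{\mathrm{sc}}(z)\to0\quad\text{uniformly for }E\in I,\ 0<\eta\le10.
\]
So $\rho_t\to\rho$ locally uniformly in $(-2,2)$. Since both are probability densities, $\gamma_{j,t}-\gamma_j\to0$ uniformly for the indices in (b). The three claims now follow from Theorem \ref{thm_dbm}. In (b) we average over $i$. In (c) we use that $\mathrm{Sine}_1$ is determined by its correlation functions.
\end{proof}

The regularity condition also survives Gaussian perturbations with correlated entries. Their operator norm may be much larger than (R2) allows.

\begin{lemma}\label{lemma_correlated}
Let $A$ be deterministic and semicircular above the scale $g=N^{-0.53}$. Let $Y$ be a centered Gaussian real symmetric matrix whose covariance is at most $\vartheta=4N^{-0.72}$ times that of the GOE. Then $A+Y$ is semicircular above the scale $g$.
\end{lemma}

\begin{proof}
For $0\le s\le1$, let $G=(A+\sqrt s\,Y-z)^{-1}$ and $m^s=\av G$, where $E$ lies in a compact subset of $(-2,2)$ and $g\le\eta\le10$. As a function of standard Gaussians, $m^s$ has Lipschitz constant at most
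\[
(2\vartheta/N)^{1/2}N^{-1/2}\eta^{-2}\le CN^{-0.3}.
\]
So $\abs{m^s-\E m^s}\le N^{-0.2}$ for all such $z$, with overwhelming probability.

Let $Y'$ be an independent copy of $Y$. Gaussian integration by parts gives $\partial_s\E m^s=\E\av{GY'GY'G}$. We compute the trace in an orthonormal eigenbasis $(u_i)$ of $A+\sqrt s\,Y$. In any such basis, the variance of $u_i\cdot Y'u_k$ is at most $2\vartheta/N$. Hence
\[
\abs{\partial_s\E m^s}\le2\vartheta\,\E\big[\av{\abs G^2}\av{\abs G}\big].
\]
Moreover,
\[
\av{\abs G^2}=\frac{\im m^s(z)}{\eta},\qquad\av{\abs G}\le C+C\sum_{k\ge0,\ 2^k\eta\le10}\im m^s(E+i2^k\eta).
\]
Put $\Psi(s)=\sup_{g\le\eta\le10}\E\im m^s(E+i\eta)$. With the concentration bound we obtain
\[
\abs{\partial_s\E m^s}\le C\vartheta g^{-1}(\log N)(1+\Psi(s))^2\le CN^{-0.18}(1+\Psi(s))^2.
\]
Since $\Psi(0)\le C$, continuity in $s$ shows that $\Psi$ stays bounded. Thus $\E m^1-m_A\to0$ uniformly, and the lemma follows from the concentration bound.
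\end{proof}

\section{The cluster matrix}\label{sec_cluster}

We now pass from the first order matrix to the true cluster. Put
\[
\beta=l^{-1/2}(\log l)^2.
\]

\begin{lemma}\label{lemma_norm}
Let $U$ be one of the fields $V_\tau$ or $h\Upsilon$. Then $\norm{BUB}\le\beta$ with overwhelming probability.
\end{lemma}

\begin{proof}
We have $U=\sum_k\sigma_k\zeta_kY_k$. Here $(Y_k)$ is an orthonormal basis of spherical harmonics, the $\zeta_k$ are independent standard Gaussians, $0\le\sigma_k\le C$, and $\sigma_k=0$ in degrees above $\Lambda$.

Let $B'$ be the part of $B$ in degrees at most $\Lambda^4$. With overwhelming probability $\norm U_\infty\le\Lambda^3$. Since $\norm{B-B'}\le C\Lambda^{-4}$, replacing $B$ by $B'$ changes $BUB$ by $O(\Lambda^{-1})$.

By completeness of the basis, $\sum_kY_k(B')^2Y_k$ is multiplication by the diagonal of the kernel of $(B')^2$. This diagonal is the constant
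\[
\frac1{4\pi}\sum_{a\le\Lambda^4}\frac{2a+1}{\abs{E_a-E_l}+l}\le C\log l.
\]
Since $\norm{B'}^2\le1/l$, it follows that
\[
v:=\Big\lVert\sum_k\sigma_k^2(B'Y_kB')^2\Big\rVert\le Cl^{-1}\log l.
\]
The tail bound for matrix Gaussian series \cite{Tr} states that the probability of $\norm{B'UB'}\ge u$ is at most $2d\,e^{-u^2/2v}$, where $d=(\Lambda^4+1)^2$ is the dimension. We take $u=\beta/2$.
\end{proof}

The next construction is a form of analytic perturbation theory \cite{Ka}. We write $\mathcal L=-\Delta-E_l$.

\begin{prop}\label{prop_phi}
There is $c_0>0$, independent of $l$, and a holomorphic map $\Phi$ from the bounded operators $K$ with $\norm K<2c_0$ to the operators on the complexification of $\cH_l$, with these properties.
\begin{enumerate}
\item[(a)] Let $K=BUB$, where $U$ is a smooth real function. Then $\Phi(K)$ is real symmetric, and its eigenvalues are the eigenvalues of $\mathcal L+U$ with indices $l^2+1,\dots,(l+1)^2$.
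\item[(b)] $\Phi(0)=0$ and $D\Phi(0)[BUB]=PUP$.
\item[(c)] If $\norm{K_0},\norm{K_1}\le c_0/2$, then
\begin{align}
\norm{\Phi(K_0+K_1)-\Phi(K_0)-D\Phi(K_0)K_1}&\le Cl\norm{K_1}^2,\label{taylor}\\
\norm{(D\Phi(K_0)-D\Phi(0))K_1}&\le Cl\norm{K_0}\norm{K_1}.\label{cross}
\end{align}
Also, for every Hilbert--Schmidt operator $K_1$,
\begin{equation}\label{cross_hs}
\norm{(D\Phi(K_0)-D\Phi(0))K_1}_{\HS}\le Cl\norm{K_0}\norm{K_1}_{\HS}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The nonzero eigenvalues of $\mathcal L$ have modulus at least $2l$. So for $\abs z=l$, the operator $J(z)=B(\mathcal L-z)B$ has an inverse of norm at most $3$. For $\norm K\le1/6$, define operators on $\cH_l$ by
\begin{align*}
S(K)&=-\frac1{2\pi il}\oint_{\abs z=l}P(J(z)+K)^{-1}P\,dz,\\
F(K)&=-\frac1{2\pi il}\oint_{\abs z=l}z\,P(J(z)+K)^{-1}P\,dz.
\end{align*}
Since $J(z)^{-1}P=-(l/z)P$, we have $S(0)=1$, $F(0)=0$ and $DF(0)K=l\,PKP$. Also $\norm{S(K)-1}\le C\norm K$ and $\norm{F(K)}\le Cl$. Choose $c_0\le1/12$ so that $\norm{S(K)-1}\le1/2$ for $\norm K<2c_0$, and set
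\[
\Phi=S^{-1/2}FS^{-1/2}.
\]
Part (b) follows from $PB=l^{-1/2}P$.

For (a), put $\epsilon=\norm K$. Then $\pm U\le\epsilon(\abs{\mathcal L}+l)$ as quadratic forms. By the min-max principle, the eigenvalues of $\mathcal L+U$ with the stated indices lie in $[-\epsilon l,\epsilon l]$, and all others have modulus greater than $l$. Let $\widetilde P$ be the spectral projection onto the former. From $(\mathcal L+U-z)^{-1}=B(J(z)+K)^{-1}B$ we get
\[
S=P\widetilde PP,\qquad F=P(\mathcal L+U)\widetilde PP.
\]
Thus $\widetilde PPS^{-1/2}$ is a real isometry from $\cH_l$ onto the range of $\widetilde P$, and it intertwines $\Phi$ with $\mathcal L+U$.

Since $\norm\Phi\le Cl$, the bounds \eqref{taylor} and \eqref{cross} are Cauchy estimates. For \eqref{cross_hs}, note that the derivative of $(J+K)^{-1}$ is $-(J+K)^{-1}K_1(J+K)^{-1}$, and expand $S^{-1/2}$ in powers of $S-1$. This gives $\norm{D\Phi(K)K_1}_{\HS}\le Cl\norm{K_1}_{\HS}$ for $\norm K<2c_0$. Now apply the Cauchy estimate to the map $K\mapsto D\Phi(K)K_1$, with values in the Hilbert--Schmidt operators.
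\end{proof}

We call
\[
\mathcal M(U)=h^{-1}\Phi(BUB)
\]
the \emph{cluster matrix} of $U$, and set it to zero if $\norm{BUB}\ge2c_0$. Its derivative in $U$ is the FBI transform of Section \ref{sec_beams}, distorted by $U$. We show that this distorted transform is still invertible.

\begin{prop}\label{prop_distorted}
Let $U$ be real and smooth, with $\norm{BUB}\le\beta$. Define a linear map on the real symmetric operators on $\cH_l$ by
\[
\mathcal A_UX=D\Phi(BUB)\big[B(T^{-1}X)B\big].
\]
Then $\norm{\mathcal A_UX-X}_{\HS}\le N^{-1/5}\norm X_{\HS}$ for large $l$.
\end{prop}

\begin{proof}
Let $f=T^{-1}X\in\mathcal E$, so that $X=D\Phi(0)[BfB]$. By \eqref{cross_hs} and Lemma \ref{lemma_hs},
\[
\norm{\mathcal A_UX-X}_{\HS}\le C\beta l\norm{BfB}_{\HS}\le Cl^{-1/4}(\log l)^3\norm X_{\HS}.\qedhere
\]
\end{proof}

\section{Local statistics}\label{sec_statistics}

We combine the previous sections in two steps. The first gives the regularity condition on a scale below $N^{-1/2}$. Fix
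\[
t=N^{-0.52}.
\]

\begin{prop}\label{prop_fine_law}
The matrix $\mathcal M(V_t)$ is semicircular above the scale $N^{-0.53}$.
\end{prop}

\begin{proof}
Let $t_1=N^{-1/12}$ and $\tau=t+t_1$. By \eqref{splitting} we may write $V_t=V_\tau+\sqrt{t_1}\,h\Upsilon$, where $X=T\Upsilon$ is a GOE matrix independent of $V_\tau$. The following bounds hold on the events of Lemma \ref{lemma_norm}.

By \eqref{taylor} with $K_0=0$,
\[
\norm{\mathcal M(V_\tau)-M_\tau}\le Cl\beta^2/h\le CN^{-1/2}(\log N)^4.
\]
Proposition \ref{prop_weak_law} and (R2) show that $\mathcal M(V_\tau)$ is semicircular above the scale $N^{-1/10}$. By Corollary \ref{cor_dbm}(a) and (R3), the matrix $\mathcal M(V_\tau)+\sqrt{t_1}\,X$ is semicircular above the scale $N^{-9/10}$. Finally, \eqref{taylor} and \eqref{cross} give
\[
\norm{\mathcal M(V_t)-\mathcal M(V_\tau)-\sqrt{t_1}\,X}\le C\sqrt{t_1}\,l\beta^2/h\le CN^{-13/24}(\log N)^4.
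\]
This is $o(N^{-0.53})$, and (R2) applies.
\end{proof}

The second step finds a GOE component, with an error smaller than the mean spacing.

\begin{prop}\label{prop_coupling}
On a suitable probability space there are a random matrix $W$, semicircular above the scale $N^{-0.53}$, and an independent GOE matrix $X'$ such that
\[
\norm{\mathcal M(V)-W-\sqrt{t'}\,X'}\le N^{-1.01}
\]
with overwhelming probability. Here $t'=(1-N^{-1/5})^2t$.
\end{prop}

\begin{proof}
Write $V=V_t+\sqrt t\,h\Upsilon$ as in \eqref{splitting}, and let $X=T\Upsilon$. Let $\mathcal A=\mathcal A_{V_t}$ if $\norm{BV_tB}\le\beta$, and let $\mathcal A$ be the identity otherwise. By Lemma \ref{lemma_norm} and \eqref{taylor}, with overwhelming probability,
\[
\norm{\mathcal M(V)-\mathcal M(V_t)-\sqrt t\,\mathcal AX}\le Ctl\beta^2/h\le CN^{-1.02}(\log N)^4.
\]

Condition on $V_t$ and put $\delta=N^{-1/5}$. The matrix $\mathcal AX$ is Gaussian, and its covariance relative to that of the GOE is $\mathcal A\mathcal A^*$. Proposition \ref{prop_distorted} gives
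\[
0\le\mathcal A\mathcal A^*-(1-\delta)^2\le4\delta.
\]
After enlarging the probability space, we can therefore write
\[
\mathcal AX=(1-\delta)X'+Y.
\]
Here $X'$ is a GOE matrix independent of $(V_t,Y)$. Given $V_t$, the matrix $Y$ is centered Gaussian, with covariance at most $4\delta$ times that of the GOE.

Set $W=\mathcal M(V_t)+\sqrt t\,Y$. Since $4\delta t=4N^{-0.72}$, Proposition \ref{prop_fine_law}, Lemma \ref{lemma_correlated} and (R3) show that $W$ is semicircular above the scale $N^{-0.53}$.
\end{proof}

It remains to remove the cutoff $\Lambda=l^{20}$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lemma_cutoff}
Almost surely, for all large $l$ and all $k\le(l+1)^2$, the $k$th eigenvalues of $H$ and $H_\Lambda$ differ by at most $1/l$.
\end{lemma}

Let $\tilde x_1\le\dots\le\tilde x_N$ be the eigenvalues of $\mathcal M(V)$. Lemmas \ref{lemma_norm} and \ref{lemma_cutoff}, Proposition \ref{prop_phi}(a) and the Borel--Cantelli lemma show that almost surely, for large $l$,
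\begin{equation}\label{x_xtilde}
\max_j\abs{x_j-\tilde x_j-c_\Lambda/h}\le CN^{-3/2}.
\end{equation}
The shift $c_\Lambda/h=O(N^{-1/2}\log N)$ is deterministic. Let $y_1\le\dots\le y_N$ be the eigenvalues of $W+\sqrt{t'}\,X'$. By Proposition \ref{prop_coupling}, with overwhelming probability,
\begin{equation}\label{xtilde_y}
\max_j\abs{\tilde x_j-y_j}\le N^{-1.01}.
\end{equation}
By (R3), Corollary \ref{cor_dbm} applies to the $y_j$ after conditioning on $W\in\mathcal G_N$, with $a=0.53$ and $b=0.52$.

\begin{proof}[Proof of Theorem \ref{thm_main1}]
The convergence of the $x_j$ to the semicircle law follows from Corollary \ref{cor_dbm}(a), (R1), \eqref{x_xtilde}, \eqref{xtilde_y} and the Borel--Cantelli lemma.

For the spacings, fix $f\in C_c^\infty(\R)$ and $0<\theta<1/2$, and define
\[
\Sigma(y)=\frac1N\sum_{\theta N\le j\le(1-\theta)N}f\big(N\rho(\gamma_j)(y_{j+1}-y_j)\big).
\]
By Corollary \ref{cor_dbm}(b), uniformly for $W\in\mathcal G_N$,
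\[
\E[\Sigma(y)\mid W]\to\Sigma_\infty:=(1-2\theta)\int f\,dp_{\GOE}.
\]

Each derivative $\partial\Sigma/\partial y_j$ is bounded by a constant. By the Hoffman--Wielandt inequality, $\Sigma(y)$ is a $C\sqrt N$-Lipschitz function of the matrix $W+\sqrt{t'}\,X'$ in the Hilbert--Schmidt norm. Given $W$, it is thus a $C\sqrt t$-Lipschitz function of standard Gaussians. The probability that it differs from its conditional mean by more than $\eps$ is at most $2e^{-c\eps^2/t}$. So for each $\eps>0$ we have $\abs{\Sigma(y)-\Sigma_\infty}\le\eps$ with overwhelming probability.

By \eqref{xtilde_y} the same is true of $\Sigma(\tilde x)$. This is a statement about the law of $\tilde x$ for each $l$, so the Borel--Cantelli lemma gives $\Sigma(\tilde x)\to\Sigma_\infty$ almost surely. Since $\Sigma$ is unchanged by a common shift, \eqref{x_xtilde} gives $\Sigma(x)\to\Sigma_\infty$ almost surely.

Let $\theta\to0$ along a sequence, and let $f$ run over a countable dense set. We find that almost surely the distribution of the $s_j$ converges vaguely to $p_{\GOE}$. The limit is a probability measure, so the convergence is weak.
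\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main2}]
Apply Corollary \ref{cor_dbm}(c) with $e_N=E-c_\Lambda/h$. The process $\{N\rho(E)(y_j-e_N)\}$ converges in distribution to $\mathrm{Sine}_1$. By \eqref{x_xtilde} and \eqref{xtilde_y}, with probability tending to one, its points are within $O(N^{-0.01})$ of those of $\{N\rho(E)(x_j-E)\}$. The two processes therefore have the same limit.
\end{proof}

\section{Appendix}

We construct $H$ by its quadratic form, as in \cite{MO}, using the exponential substitution of Hairer and Labb\'e \cite{HL}. We keep track of the rate of convergence. Let
\[
\varphi_\Lambda=-\kappa\sum_{1\le a\le\Lambda}E_a^{-1}P_a\xi,\qquad Z_\Lambda=\abs{\nabla\varphi_\Lambda}^2-c_\Lambda.
\]
Then $\Delta\varphi_\Lambda=\kappa(\xi_\Lambda-P_0\xi)$ and $\E Z_\Lambda=0$. For $u=e^{\varphi_\Lambda}v$, an integration by parts gives
\begin{equation}\label{form}
(H_\Lambda u,u)=\int e^{2\varphi_\Lambda}\abs{\nabla v}^2-\int Z_\Lambda e^{2\varphi_\Lambda}v^2+\kappa P_0\xi\int e^{2\varphi_\Lambda}v^2.
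\end{equation}

\begin{lemma}\label{lemma_rate}
There are random elements $\varphi\in C^{1/2}(\Sp)$ and $Z\in H^{-1/4}(\Sp)$ such that
\[
d_\Lambda:=\norm{\varphi-\varphi_\Lambda}_{C^{1/2}}+\norm{Z-Z_\Lambda}_{H^{-1/4}}
\]
satisfies $\E d_\Lambda^2\le C\Lambda^{-1/2}\log\Lambda$ for $\Lambda\ge2$.
\end{lemma}

\begin{proof}
Let $\Lambda'>\Lambda$. At each point, the Gaussian field $(1-\Delta)^{3/8}(\varphi_{\Lambda'}-\varphi_\Lambda)$ has variance at most $C\sum_{a>\Lambda}a^{-3/2}\le C\Lambda^{-1/2}$. The embedding $W^{3/4,16}\subset C^{1/2}$ gives the bound for $\varphi$.

Let $Y\in\cH_L$ be a unit vector. For $u_a\in\cH_a$ and $u_b\in\cH_b$ we have
\[
\int Y\,\nabla u_a\cdot\nabla u_b=\tfrac12(E_a+E_b-E_L)\int Yu_au_b.
\]
If $\mu(a,b,L)\ne0$, then $\abs{E_a+E_b-E_L}\le4ab$ and $\max(a,b)\ge L/2$. The variance of a Gaussian quadratic form is twice the squared Hilbert--Schmidt norm of its matrix. Hence \eqref{plancherel} and \eqref{sum_rule} give, with $R=\max(L,\Lambda)$,
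\[
\E(Z_{\Lambda'}-Z_\Lambda,Y)^2\le C\sum_{1\le a\le b,\ b>\Lambda}\frac{\mu(a,b,L)}{a^2b^2}\le C\sum_{a\ge1}\frac{1}{a\max(a,R)^2}\le C\frac{\log R}{R^2}.
\]
We multiply by $(2L+1)(1+E_L)^{-1/4}$ and sum over $L$. The result is at most $C\Lambda^{-1/2}\log\Lambda$. Letting $\Lambda'\to\infty$ proves the lemma.
\end{proof}

Functions in $C^{1/2}$ are multipliers of $H^{1/4}$, and $\norm{v^2}_{H^{1/4}}\le C\norm v_{H^{5/8}}^2$ in two dimensions. So for every $\eps>0$,
\[
\abs{(Z,e^{2\varphi}v^2)}\le C\norm v_{H^{5/8}}^2\le\eps\norm{\nabla v}_2^2+C_\eps\norm v_2^2,
\]
where the constants now depend on the realization. Thus \eqref{form}, with $(\varphi,Z)$ in place of $(\varphi_\Lambda,Z_\Lambda)$, is a closed semibounded form $q(v)$ on $H^1(\Sp)$. The operator $H$ is the one associated with the form $e^\varphi v\mapsto q(v)$.

\begin{proof}[Proof of Lemma \ref{lemma_cutoff}]
For $\Lambda=l^{20}$, Lemma \ref{lemma_rate} shows that $d_\Lambda>l^{-4}$ has probability $O(l^{-2}\log l)$. So almost surely $d_\Lambda\le l^{-4}$ for all large $l$.

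Let $q_\Lambda(v)$ be the right side of \eqref{form}, and put $n(v)=\int e^{2\varphi}v^2$ and $n_\Lambda(v)=\int e^{2\varphi_\Lambda}v^2$. By the estimates above, $q+Cn$ is comparable to $\norm v_{H^1}^2$ for large $C$, and
\[
\abs{q-q_\Lambda}\le Cd_\Lambda\norm v_{H^1}^2,\qquad\abs{n-n_\Lambda}\le Cd_\Lambda n.
\]
The first fact and the min-max principle give $\abs{\lambda_k}\le Ck$. The two inequalities give
\[
\abs{q/n-q_\Lambda/n_\Lambda}\le Cd_\Lambda(1+\abs{q/n}).
\]
By the min-max principle again, the $k$th eigenvalues of $H$ and $H_\Lambda$ differ by at most $Ckd_\Lambda$. For $k\le(l+1)^2$ this is $O(l^{-2})$.
\end{proof}

\end{document}
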